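# A Super-Constant Step Lower Bound for Randomized Test-and-Set

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every randomized leader election or test-and-set algorithm for $n$ processes using read/write registers has expected step complexity $\Omega(\log\log\log\log n)$ against the strong adversary. This is the first super-constant lower bound with no restriction on contention, register size or space. It separates the strong adversary from the oblivious one, against which $O(\log^* n)$ steps suffice. The proof's scheduling strategy maintains an invariant resembling the resource invariants of concurrent quantitative separation logic.

## 1. Introduction

In leader election, asynchronous processes communicate through atomic registers and each returns *win* or *lose*. At most one may win, and not all may lose. A test-and-set object solves leader election directly.

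The *expected step complexity* of an algorithm is the expectation of the largest number of steps taken by any process, under the worst adversary. Giakkoupis and Woelfel [15] call this the expected max-step complexity. The *strong* adversary sees all past coin flips, while the *oblivious* adversary fixes the schedule in advance. Logarithms are to base 2 unless marked.

### Previous results

**Upper bounds.** Against the strong adversary, the best bound is still the $O(\log n)$ tournament of Afek, Gafni, Tromp and Vitányi [1] from 1992. Against the oblivious adversary, Alistarh and Aspnes [2] achieved $O(\log\log n)$, and Giakkoupis and Woelfel [15] achieved $O(\log^* n)$. In message passing, Alistarh, Gelashvili and Vladu [6] achieved time $O(\log^* n)$ even against the strong adversary.

**Lower bounds.** All known super-constant lower bounds restrict the algorithm.

- If at most $w$ processes can be simultaneously poised to write to one register, then $\Omega(\log n/\log w)$ steps are needed (Attiya and Ellen [9]; Alistarh, Gelashvili and Nadiradze [5]).
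- If at most $v$ different values can be simultaneously pending on one register, then $\Omega(\log n/(\log\log n+\log v))$ steps are needed (Alistarh, Ellen and Fedorov [4]).

Both bounds are trivial for unrestricted algorithms, and both are proved by finding long solo executions. Alistarh and Ellen [3] recently showed that this method cannot give an unrestricted bound, by constructing an obstruction-free algorithm with constant solo step complexity. They explicitly leave open whether a super-constant lower bound holds against the strong adversary. The lack of such a bound is also noted in [6, 15].

### New results

We answer that question.

**Theorem 1.** Let $n$ be sufficiently large, and put
$$T=\Big\lfloor\log_5\log_4\big(\tfrac12\log\log n\big)\Big\rfloor,\qquad K=\big\lfloor 2^{\sqrt{\log n}}\big\rfloor .$$
For every randomized $n$-process leader election or test-and-set algorithm from registers, there is a strong adversary under which, with probability at least $1-1/K$, at least $K-1$ processes each take $T$ steps without returning. In particular, the expected step complexity is $\Omega(\log\log\log\log n)$.

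This bound grows faster than $\log^* n$. So neither of the $O(\log^* n)$ results above extends to registers under the strong adversary.

Theorem 1 follows from a statement about arbitrary algorithms. Call a set $Q$ of processes *isolated* in an execution if, whenever a member of $Q$ reads a register that has already been written, the last preceding write was by a member of $Q$. Put
$$F(T)=2^{4^{5^T}}.$$

**Theorem 2 (Isolation).** Let $T\ge1$ and $K\ge2$ be integers, and let $n\ge K^{F(T)}$. For every randomized $n$-process algorithm from registers, some strong adversary produces, with probability at least $1-1/K$, a finite execution containing $K$ disjoint nonempty isolated sets, each of whose members has returned or taken $T$ steps.

Section 7 gives further consequences for sifters, set agreement and algorithms with few registers. The proofs use no external results.

### The idea and its sources

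To hide groups of processes from one another, the adversary overwrites popular registers using processes that it paused just before a write. A process used in this way becomes visible to a group and might be that group's winner, so it must be run as well. It then accesses further registers, which calls for further paused processes. The difficulty is to show that this regress ends.

The argument uses an invariant in the spirit of Fesefeldt, Katoen and Noll [12]. They describe shared memory by a *qualitative* resource invariant and keep all probability mass *local* to threads with separate heaps. Coin outcomes that would break the invariant are written off by the thread responsible. Each thread's success probability can then be bounded from below without considering the other threads.

Here a "thread" is a whole group of processes, run without interruption. The invariant says:

> Every popular register that has not been opened holds its initial value. Opened registers may hold anything.

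We compute each group's success probability in isolation. The scheduler freezes a group whose coins go wrong, so its failure does not affect the others. Two further things are needed:

- The invariant has to be constructed for an arbitrary program (Sections 3 and 4).
- The groups' local heaps have to be shown separate, although the program may use any address (Section 5).

We also use covering and block writes [10, 16], the use of copies of a process as coverers [13], and the distinction between low and high contention [8]. Our choice of patterns is the maximal-kernel argument from proofs of the sunflower lemma [7, 11].

## 2. Model, and proof of Theorem 1

There are countably many multi-writer registers. They have fixed initial values and hold values from a countable domain. A *step* is one read or write.

Each process has an identifier in $\{1,\dots,n\}$ and an independent random tape. On invocation and after each step, it computes locally and flips coins until it returns or is *poised* to take its next step. Every process takes at least one step before returning. The code may depend on $n$ and on the identifier.

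The strong adversary chooses who moves next, knowing the entire past. Our adversary looks only at which processes have returned, and at the type and register of each pending step. It produces a finite execution, which can be continued by any fair schedule, so no crashes are needed.

A leader election algorithm satisfies two conditions in every execution:

- **(L1)** At most one process wins.
- **(L2)** If some process participates and all participants have returned, then one of them has won.

**Proof of Theorem 1 from Theorem 2.** We have $F(T)\le\sqrt{\log n}$, so $K^{F(T)}\le n$. Consider an execution with $K$ isolated sets as in Theorem 2, and let $Q$ be one of them.

Delete all processes outside $Q$ from the execution. Every remaining read returns the same value as before. The result is therefore a legal execution whose participants are exactly $Q$. By (L2), either $Q$ contains a winner, or some member of $Q$ has taken $T$ steps without returning. By (L1), at most one of the $K$ sets contains a winner. ∎

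Sections 3–6 prove Theorem 2. Fix the algorithm, $T$, $K$ and $n$.

### Parameters

Set
$$B=2^{5^T},\qquad Z=BT,\qquad L=K^{B^2}.$$
There will be *phases* $i=0,\dots,B-1$, each with *rounds* $t=1,\dots,T$. Round $t$ of phase $i$ is *stage* $iT+t$. For $0\le a\le Z$, define
$$L_a=L^{(4B+1)^{Z-a}},\qquad \delta_a=L_a^{-4}.$$
The thresholds $\delta_a$ increase with $a$. Since $L_{a-1}=L_a\delta_a^{-B}$,
$$L_a=L\prod_{b=a+1}^{Z}\delta_b^{-B}.\tag{1}$$
We also need
$$L\ge 2K(6B)^B\ge4B^3Z^2,\qquad L_0^3\le n.\tag{2}$$
The first chain follows from $B\ge32$, $6B\le2^{B/4}$ and $Z\le B^2$. For the last inequality, put $h=5^T=\log B$. Then
$$\log\big(3B^2(4B+1)^{Z}\big)\le 2h+2+BT(h+3)\le Bh^2\le B^2,$$
so $L_0^3\le K^{2^{B^2}}=K^{F(T)}$.

## 3. An ideal experiment

We first define how one group runs in isolation. Sections 5 and 6 realize many copies of this experiment in the actual memory.

### Agents and groups

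An *agent* is a uniformly random identifier together with a fresh random tape. It follows the code for that identifier, so its next operation is determined by the responses it has received.

After returning, an agent forever reads a dummy register that nobody writes. It does the same if it receives a response for which its code is undefined. Dummy reads are bookkeeping and are not performed in the real execution. In the ideal experiment, two agents may have the same identifier.

A *group* is a finite set of agents with their local states, together with a *private memory*. This is a finite partial map from registers to values. A private write updates the map. A private read returns the stored value if there is one, and the register's initial value otherwise.

### Trials

By induction on $i$, we define a random experiment called a *trial of phase $i$*. It either fails or outputs a group. Let $\nu_i$ be the law of the output, conditioned on success.

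Phase $i$ also determines a finite, non-random set $S_i$ of *slots*. Each slot $s$ has a fixed register $g(s)$ and a fixed *depth* $d(s)\in\{1,\dots,T\}$. The outputs will satisfy:

> **(O)** Each slot $s\in S_i$ designates a distinct agent that has performed $d(s)-1$ operations and is poised to write to $g(s)$. Every other agent of the group has performed exactly $T$ operations.

The registers *open* in phase $i$ are
$$O_i=\{g(s): s\in S_j,\ j<i\}.$$

A trial of phase $i$ starts with one fresh agent, its *seed*, which occupies a special slot $*$ of depth $0$. The private memory is empty. The trial also has its own *public memory*, in which every register has its initial value. The public memory is discarded when the trial ends.

To *recruit* a phase $j<i$, the trial does the following:

- It draws an independent sample from $\nu_j$ and adds the sample's agents to its group.
- It merges the sample's private memory into its own, with incoming entries taking precedence.
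- It lets the agents in the slots $S_j$ perform their pending writes on the public memory.

Each phase is recruited at most once per trial. Round $t$ has four parts.

1. Recruit every not yet recruited $j<i$ for which $S_j$ has a slot of depth less than $t$. A slot is now *active* if it is $*$ or belongs to a recruited phase, has depth less than $t$, and has not been parked in this trial.

2. **Test.** Compare the pending operations with a fixed *pattern* $\kappa_{i,t}$, chosen below. A pattern is a partial map from active slots to pairs (read or write, register). The trial fails unless every slot in the pattern's domain is poised as prescribed. Values to be written are not tested.

3. Recruit every not yet recruited $j<i$ for which $S_j$ has a slot on a register named in $\kappa_{i,t}$.

4. Process the active slots in order.
   - A slot outside the domain of $\kappa_{i,t}$ performs its operation on the private memory.
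   - A slot for which $\kappa_{i,t}$ prescribes a write to a register outside $O_i$ is *parked*. It does nothing more in this trial.
   - Every other slot performs its operation on the public memory.

A trial that passes all $T$ tests outputs its group. For each slot $s$ parked in round $t$ on register $r$, the set $S_i$ contains a new slot $(s,i)$ with depth $t$ and register $r$.

Phases are recruited in increasing order. We fix once and for all an enumeration of all possible slot names and all patterns, and use it to order slots and break ties.

Which phases are recruited in each round, and which slots are active or parked, does not depend on the coins, as long as the trial has not failed.

A slot of depth $d<T$ is recruited by the start of round $d+1$. After recruitment its agent has performed $d$ operations, and it stays idle until round $d+1$. Hence every active agent has performed exactly $t-1$ operations at the test of round $t$. Property (O) follows by induction.

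### Choosing the patterns

Let $a=iT+t$. For a pattern $\kappa$, let $\mu(\kappa)$ be the probability that the pending operations in round $t$ match $\kappa$, conditioned on passing the earlier tests of this trial. Call $\kappa$ *admissible* if
$$\mu(\kappa)\ge\delta_a^{|\kappa|},$$
where $|\kappa|$ is the size of its domain. The empty pattern is admissible.

Let $k$ be the largest size of an admissible pattern. Let $\kappa_{i,t}$ be the first pattern that maximizes $\mu$ among patterns of size $k$. The maximum exists, because there are finitely many domains and the values of $\mu$ on each domain sum to 1.

This choice has two properties.

- **(P1)** The test is passed with conditional probability at least $\delta_a^{k}>0$. In particular, $\nu_i$ is well defined.
- **(P2)** Let $s$ be an active slot outside the domain of $\kappa_{i,t}$, and let $r$ be any register. Conditioned on passing tests $1,\dots,t$, the pending operation of $s$ is on $r$ with probability at most $2\delta_a$.

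For (P2), extend $\kappa_{i,t}$ by prescribing either operation type on $r$ for $s$. The extension is not admissible, so its probability is below $\delta_a^{k+1}\le\delta_a\,\mu(\kappa_{i,t})$.

**Example.** In Lamport's splitter, a process writes its identifier to $X$, reads $Y$, and returns if $Y=1$. Otherwise it writes 1 to $Y$ and reads $X$.

Phase 0 parks its seed on $X$. In phase 1, the seed and a recruited agent both write $X$ and read $Y=0$, and both are parked on $Y$. Phase 2 recruits both earlier phases, and all four agents finish without anyone being parked. Such a trial overwrites $X$ and $Y$ before reading them, so it cannot notice other trials of phase 2.

## 4. Some phase parks nobody

Opening a register can change everything that agents do after accessing it. Their new behaviour can in turn open more registers. The next lemma shows that this stops after a number of phases that does not depend on $n$ or on the algorithm.

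**Lemma 3.** The total number of slots, including $*$, is less than $B$. Consequently $S_f=\varnothing$ for some $f\le B-1$.

**Proof.** The *script* of round $t$ of phase $i$ consists of four items:

- the phases recruited in part 1;
- the pattern;
- the phases recruited in part 3;
- the set of slots parked in part 4.

A round depends on $i$ only through its script. So if two phases have the same scripts in rounds $1,\dots,t-1$, those rounds are the same random experiment.

Let $c_t$ be one plus the number of $i\le B-2$ such that phases $i$ and $i+1$ have different scripts in some round $\le t$. Let $m_t$ be the total number of slots of depth at most $t$. Then $c_0=m_0=1$.

Fix $t\ge1$, and write $c=c_{t-1}$ and $m=m_{t-1}$. At most $m$ slots are active in round $t$ of any phase. We claim that
$$c_t\le(c+m-1)(m+1)^2,\qquad m_t\le m(1+c_t).\tag{3}$$

Cut the sequence of phases between $i$ and $i+1$ if their scripts differ before round $t$, or if $S_i$ has a slot of depth less than $t$. There are at most $(c-1)+(m-1)$ cuts, and hence at most $c+m-1$ intervals.

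Within one interval, the earlier rounds are the same experiment, and part 1 of round $t$ recruits the same phases. So the active slots and the function $\mu$ are the same throughout the interval. The threshold does not decrease with $i$, so the largest admissible size $k$ does not increase. For fixed $\mu$, the chosen pattern depends only on $k\in\{0,\dots,m\}$. The interval therefore splits into at most $m+1$ subintervals on which the pattern is constant.

Within a subinterval, parts 3 and 4 can differ between phases $i$ and $i+1$ only if $S_i$ has a slot on a register named in the pattern. Such a register is not open in phase $i$, and is open in every later phase. This happens at most once for each of the at most $m$ registers in the pattern. So each subinterval splits into at most $m+1$ pieces on which the scripts of rounds $1,\dots,t$ are constant. This proves the first inequality in (3).

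Now suppose phase $i\le B-2$ parks a slot in round $t$. Its register is open in phase $i+1$, where nobody can be parked on it. The two phases therefore have different scripts in round $t$. Counting the last phase as well, at most $c_t$ phases create slots of depth $t$. Each creates at most $m$, which proves the second inequality.

Finally, suppose $c,m\le u-1$ with $u\ge2$. Then (3) gives
$$c_t\le(2u-3)u^2\le2u^3-1,\qquad m_t\le 2u^3(u-1).$$
Both are at most $u^5-1$. Starting from $u=2$, we get $m_T\le2^{5^T}-1=B-1$. The $B$ sets $S_i$ are disjoint, so one of them is empty. ∎

Fix such an $f$. By (O), every agent in the output of a phase-$f$ trial has performed exactly $T$ operations.

For a stage $a=iT+t$ with $1\le t\le T$, let $q_a$ be the probability that a phase-$i$ trial passes tests $1,\dots,t$. Let $\pi_i=q_{iT+T}$ be its success probability. By (P1) and Lemma 3, the test at stage $b$ is passed with conditional probability at least $\delta_b^B$. Therefore
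$$\frac1{\pi_i}\le\prod_{b=iT+1}^{iT+T}\delta_b^{-B},\qquad \frac{q_a}{\pi_i}\le\prod_{b=a+1}^{iT+T}\delta_b^{-B}.\tag{4}$$

## 5. Many trials with separate private memories

We obtain the samples from $\nu_j$ by repeating trials.

A *batch of phase $j$* is a list of $M_j=\lceil4B/\pi_j\rceil$ *nodes* of phase $j$. Build a forest whose top level consists of $2K$ batches of phase $f$. Each node of phase $i$ has its own independent seed, and has as its children one batch of phase $j$ for every $j<i$.

Evaluate all nodes from the bottom up. A node runs the trial of its phase. To recruit $j$, it takes the output of the first successful node in its phase-$j$ batch. If there is none, it fails at that moment. All memories are still the ideal ones.

**Lemma 4.** Let $x$ be a node of phase $i$, and let $a=iT+t$ with $1\le t\le T$.

1. Conditioned on success, the output of $x$ has law $\nu_i$.
2. The node passes test $t$ with probability at most $q_a$. A given slot makes a private access to a given register in round $t$ with probability at most $2\delta_aq_a$.
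3. A batch of phase $i$ has no successful node with probability at most $1/(2B)$.

Statements 1 and 2 remain true if subtrees are deleted from the forest.

**Proof.** We use induction on $i$. For $j<i$, let $e_j$ indicate that the phase-$j$ batch below $x$ has a successful node. If it does, let $Q_j$ be the first successful output. Otherwise let $Q_j$ be an auxiliary independent sample from $\nu_j$.

By induction, $Q_j$ has law $\nu_j$ whatever the value of $e_j$. Different batches use different seeds. So the seed of $x$, all the $e_j$ and all the $Q_j$ are mutually independent.

The node runs exactly the trial of Section 3 on its seed and the $Q_j$, except that it stops if it must recruit some $j$ with $e_j=0$. Together with (P2), this gives statement 2.

The node succeeds exactly when that trial succeeds and $e_j=1$ for a fixed set of indices $j$. This gives statement 1. Neither argument uses the batch sizes, so both survive deletions.

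In the full forest, induction shows that all the $e_j$ equal 1 with probability at least $1/2$. So $x$ succeeds with probability at least $\pi_i/2$. A batch then has no successful node with probability at most
$$(1-\pi_i/2)^{M_i}\le e^{-2B}\le 1/(2B).\qquad∎$$

**Lemma 5.** The forest has at most $L_0$ nodes. If $N_i$ is the number of nodes of phase $i$, then $N_iq_a\le L_a$ for every stage $a$ of phase $i$.

**Proof.** Put $U_i=2K+\sum_{j=i}^fN_j$, so that $U_{f+1}=2K$. There are at most $U_{i+1}$ batches of phase $i$. Hence
$$U_i\le(1+M_i)U_{i+1}\le(6B/\pi_i)\,U_{i+1}.$$
By (2), it follows that $U_i\le L\prod_{j=i}^f\pi_j^{-1}$. Both claims now follow from (4) and (1). ∎

Thus the expected number of nodes that pass stage $a$ is bounded in terms of the thresholds of *later* stages only. This is why we could choose $\delta_a$ much smaller than the reciprocal of that number.

At a given moment in the run of a node $y$, say that $x$ is *merged into* $y$ if $x=y$, or if $y$ has already recruited the output of a child into which $x$ was merged. The current group of $y$ consists of the seeds of the nodes merged into it.

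Let $G$ be the set of registers named in any pattern, so $|G|\le BZ$. Every public operation is on a register of $G$. A *conflict* is either of the following:

- **(C1)** a private access to a register of $G$;
- **(C2)** private accesses $\alpha$ by node $x$ and $\beta$ by node $y$ to the same register, where the stage of $\alpha$ is at most that of $\beta$, and $x$ is not merged into $y$ at the time of $\beta$.

This includes accesses by nodes that later fail and by nodes whose outputs are never used.

**Lemma 6.** The probability of a conflict is at most $1/L$.

**Proof.** A potential private access is specified by a node, a round and one of fewer than $B$ slots. By Lemmas 4 and 5, (C1) has probability at most
$$\sum_{a=1}^Z BL_a\cdot2\delta_a\cdot BZ\le\frac{2B^2Z^2}{L^3}.$$

For (C2), fix potential accesses $\alpha$ of $x$ and $\beta$ of $y\ne x$, at stages $a\le b$. We claim that they form a conflict with probability at most
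$$2B\,\delta_a\,q_a\,q_b.\tag{5}$$
The phase of $y$ is at least that of $x$, so $y$ is not a descendant of $x$. There are two cases.

*Case 1: $x$ is not a descendant of $y$.* The two subtrees are disjoint, so the two runs are independent. By Lemma 4,
$$\sum_r\Pr[\alpha\text{ occurs on }r]\,\Pr[\beta\text{ occurs on }r]\le2\delta_aq_aq_b.$$

*Case 2: $x$ is a descendant of $y$.* Suppose the conflict occurs. Since $x$ is not merged into $y$, some node $z\neq y$ on the path from $x$ to $y$ is not recruited by its parent. If that parent is $y$, this means not recruited before $\beta$.

Delete the subtree rooted at $z$. In the relevant part of its run, the parent of $z$ either does not consult the batch containing $z$, or consults it and finds that $z$ is not its first successful node. In both situations the deletion leaves that part of its run unchanged. So the run of $y$, up to and including $\beta$, is unchanged.

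The conflict therefore implies that, for some $z$ on the path, $\alpha$ in the original forest and $\beta$ in the forest without $z$'s subtree occur on the same register. For fixed $z$, these two accesses depend on disjoint sets of seeds. Lemma 4 applies to both, so the computation of Case 1 gives probability at most $2\delta_aq_aq_b$. There are fewer than $B$ choices of $z$, which proves (5).

Now sum (5) over all pairs, using Lemma 5 and $L_b\le L_a$. The probability of (C2) is at most
$$\sum_{a\le b}2B\delta_a\,(BL_a)(BL_b)\le2B^3Z\sum_{a=1}^ZL_a^{-2}\le\frac{2B^3Z^2}{L^2}.$$
By (2), the two bounds add up to at most $1/L$. ∎

## 6. The real execution

The patterns and the shape of the forest depend only on the algorithm and the parameters, so the adversary knows them in advance.

The adversary assigns an independent uniform identifier to every node. If two identifiers coincide, it gives up. Otherwise each seed is a distinct real process, and we identify the seed's tape with that process's tape.

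The adversary then runs the nodes one at a time, in increasing order of phase. For each node it follows the rules of Sections 3 and 5, except that every non-dummy operation, public or private, is performed on the one real memory. It carries out the tests by inspecting pending steps. When a node fails, the processes in its group are left paused. No future coin flips are consulted, so this is a strong adversary.

**Lemma 7.** Suppose the identifiers are distinct and the ideal evaluation has no conflict. Then every real read returns the same value as in the ideal evaluation. Moreover, the last preceding real write to its register, if there is one, was by a member of the reader's current group.

**Proof.** We first show that two private memories being merged always have disjoint domains. A common register would have been written by a node $x'$ merged into the incoming sample, and also by a second node. That second node is either the recruiting node, before $x'$ was merged into it, or a node in or below a different batch. Both possibilities are conflicts of type (C2).

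Now use induction along the real execution. Suppose it has agreed with the ideal evaluation so far. Consider a read of register $r$ in the run of a node $y$ of phase $i$.

*The read is public and $r\notin O_i$.* Since $r\in G$, no private access touches $r$. Every public write so far was to a register in $O_j\subseteq O_i$ for some $j\le i$. So $r$ has never been written, and both reads return its initial value. This is the resource invariant.

*The read is public and $r\in O_i$.* Again no private access touches $r$. The current pattern names $r$. By part 3 of the round, $y$ has recruited a phase with a slot on $r$, so its own run already includes a public write to $r$. No other node has run since that write. Both reads therefore return the last public write to $r$ in the run of $y$, which was made by a member of its group.

*The read is private.* Then $r\notin G$, so all accesses to $r$ are private. If $r$ has never been written, both reads return its initial value.

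Otherwise, let $x$ be the node that made the last write to $r$. Then $x$ is merged into $y$. Indeed, if $x$ has a smaller phase, this follows from the absence of (C2). If $x\ne y$ had the same phase, neither node could be merged into the other, and the two accesses would conflict in one order or the other.

The entry created by that write has therefore been passed up to $y$. No later write replaced it. No merge replaced it either, because merged domains are disjoint. So both reads return that value, and the writer belongs to the group of $y$. ∎

**Proof of Theorem 2.** Consider three bad events.

- Two identifiers coincide. By Lemma 5 and (2), this has probability at most $L_0^2/n\le1/L$.
- There is a conflict. By Lemma 6, this has probability at most $1/L$.
- At least $K$ of the $2K$ top-level batches have no successful node. The batches are independent, so by Lemma 4 this has probability at most $4^K(2B)^{-K}\le16^{-K}$.

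Their total probability is at most $2/L+16^{-K}\le1/K$.

Suppose none of them occurs. By Lemma 7, the real execution follows the ideal evaluation, so at least $K$ top-level nodes succeed. Their groups are nonempty and pairwise disjoint.

A member of such a group takes steps only in the runs of nodes that are eventually merged into the top-level node. Its current group is therefore always a subset of the final group. By Lemma 7, the final group is isolated. Since $S_f=\varnothing$, each member has performed $T$ operations, counting dummy reads. So it has returned or taken $T$ real steps.

Finally, by averaging, some fixed assignment of distinct identifiers achieves the same success probability. The adversary can thus be taken deterministic. ∎

## 7. Further consequences

A *sifter*, or group election, is required to satisfy only (L2), and aims to have few winners. Against the oblivious adversary, a constant number of steps leaves $O(\log n)$ winners in expectation [15]. Against the strong adversary, polynomially many must remain.

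**Corollary 8.** Suppose every process of a sifter returns within $T$ steps, and $K=\lfloor n^{1/F(T)}\rfloor\ge2$. Then a strong adversary forces at least $K$ winners with probability at least $1-1/K$.

**Proof.** As in the proof of Theorem 1, each isolated set contains a winner. ∎

In *$k$-set agreement*, each process returns the input of a participant, and at most $k$ distinct values may be returned.

**Corollary 9.** For every $k<\lfloor2^{\sqrt{\log n}}\rfloor$, randomized $k$-set agreement from registers, with inputs in $\{1,\dots,n\}$, has expected step complexity $\Omega(\log\log\log\log n)$ against the strong adversary.

**Proof.** Use identifiers as inputs, and take $T$ and $K$ as in Theorem 1. A member of an isolated set can return only an identifier from that set. Since $K>k$, there is an isolated set in which nobody has returned, and all its members have taken $T$ steps. ∎

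The bound improves by an exponential when there are few registers. The next result covers all algorithms that use the optimal $\Theta(\log n)$ space [14, 16].

**Theorem 10.** A randomized leader election algorithm that uses $R\le2^{\sqrt{\log n}}$ registers has expected step complexity $\Omega(\log\log\log n)$ against the strong adversary.

**Proof.** Repeat the construction with $\delta_a=1/(2R+2)$ at every stage. Lemmas 3, 4 and 7 are unchanged.

Counting the dummy register, there are at most $2R+2$ pairs (type, register). By the pigeonhole principle, some pattern defined on all active slots is admissible. So there are no private accesses, and hence no conflicts.

The proof of Lemma 5 bounds the number of nodes by
$$L(2R+2)^{BZ}\le\big(K(2R+2)\big)^{B^3}.$$
If $n\ge(K(2R+2))^{3B^3}$, identifiers coincide with probability at most $1/L$, and the conclusion of Theorem 2 follows as before.

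Take $K=2$. The condition then holds whenever $B^3=8^{5^T}\le\sqrt{\log n}/6$ and $n$ is large. This allows $T=\Omega(\log\log\log n)$. Conclude as in the proof of Theorem 1. ∎

**What remains open.** We have shown that the expected step complexity of test-and-set against the strong adversary is unbounded and grows faster than $\log^* n$. We have not determined its order of growth, which lies between $\log\log\log\log n$ and $\log n$. Our bound concerns the expected maximum over processes, and does not bound the expected number of steps of one process fixed in advance.
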